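\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\vol}{\mathrm{vol}}
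\newcommand{\av}[2]{[\![#1]\!]_{#2}}

\title{Compact spaces with holonomy G$_2$\\ and circles of nodal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper constructs compact 7-dimensional spaces with holonomy exactly G$_2$ whose singular set consists of one or two circles. Along each circle the G$_2$ structure converges at a polynomial rate to the product of a circle with the nodal Calabi-Yau cone. Gao Chen's twisted connected sum approach to such spaces met an infinite dimensional obstruction space, and his gluing theorem gave only holonomy contained in $\mathrm{SU}(3)$. We prove that the twisted gluing can be carried out when the building blocks have a suitable finite symmetry exchanging the two small resolutions of each node. Blocks with this symmetry are obtained from a family of sextic double solids with one node.
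\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to prove that compact spaces with holonomy G$_2$ and nodal singularities along circles exist. The local model is built from the cone
\[C=\{z_1^2+z_2^2+z_3^2+z_4^2=0\}\subset\CC^4\]
with its Calabi-Yau cone structure $(\omega_C,\Omega_C)$ and radius function $r$. The product of $C$ with a line or a circle, with coordinate $\theta$, carries the torsion-free G$_2$ structure
\[\varphi_0=d\theta\wedge\omega_C+\Rea\Omega_C.\]

\begin{definition}\label{def-nodal}
Let $M$ be a compact Hausdorff space and let $\Sigma\subset M$ be a finite disjoint union of circles such that $M^{\reg}=M\setminus\Sigma$ is a smooth 7-manifold. A G$_2$ structure $\varphi$ on $M^{\reg}$ has \emph{nodal singularities along $\Sigma$} with rate $\mu>0$ if the following holds for each circle. For some $\ell>0$ there is a homeomorphism $\Psi$ from a neighborhood of $(\R/\ell\Z)\times\{0\}$ in $(\R/\ell\Z)\times C$ onto a neighborhood of the circle, which is a diffeomorphism between the smooth parts, such that
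\[|\nabla^j(\Psi^*\varphi-\varphi_0)|=O(r^{\mu-j})\quad\text{for all }j\ge0\]
with respect to the metric of $\varphi_0$.
\end{definition}

\begin{theorem}\label{thm-main}
For $k=1$ and for $k=2$ there is a compact space $M$ with a torsion-free G$_2$ structure that has nodal singularities along exactly $k$ circles. The manifold $M^{\reg}$ is simply connected and its holonomy group is equal to G$_2$.
\end{theorem}

In dimension 6, compact Calabi-Yau spaces with conical metrics at their nodes were obtained by Hein-Sun \cite{HeinSun}. In dimension 7, the constructions of Joyce \cite{JoyceBook}, Kovalev \cite{Kovalev}, Corti-Haskins-Nordstr\"om-Pacini \cite{CHNP2} and Joyce-Karigiannis \cite{JoyceKarigiannis} give manifolds and orbifolds. For isolated conical G$_2$ singularities there are a desingularization theory \cite{Karigiannis}, a deformation theory \cite{KarigiannisLotay}, non-compact examples (see \cite{FHN2}) and a study of structures with torsion \cite{SaEarpStein}. The spaces in Theorem \ref{thm-main} are not orbifolds, even topologically, because the link of $C$ is $\Sp^2\times\Sp^3$. As far as we know, they are the first compact spaces with holonomy G$_2$ and non-orbifold singularities.

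The idea of producing them as twisted connected sums of nodal building blocks is due to Corti-Haskins-Nordstr\"om-Pacini (Section 8.4.5 of \cite{CHNP2}). The closest earlier work is that of Chen \cite{Chen}. He constructed asymptotically cylindrical Calabi-Yau metrics with nodes, found a matching pair, and proved a gluing theorem for the untwisted sum, whose holonomy lies in $\mathrm{SU}(3)$. For the twisted sum he found an infinite dimensional obstruction space, coming from the closed and coclosed forms
\begin{equation}\label{eq-obstruction}
e^{in\theta}\big(K_0(|n|r)\,d\theta+i\,\mathrm{sgn}(n)K_1(|n|r)\,dr\big)\wedge\phi,\qquad n\in\Z\setminus\{0\}.
\end{equation}
Here $K_0,K_1$ are Bessel functions and $\phi$ is the harmonic 2-form of the link.

Our starting point is that one symmetry can remove all these forms at once. A linear isometry of $C$ which exchanges the two rulings of the quadric surface $\mathbb{P}(C)\cong\CP^1\times\CP^1$ sends $\phi$ to $-\phi$. This suggests the following definition, in which $\Sp^1=\R/2\pi\Z$.

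\begin{definition}\label{def-block}
A \emph{symmetric block} consists of a connected complex threefold $V$ whose singularities are finitely many nodes, a Calabi-Yau structure $(\omega,\Omega)$ on $V^{\reg}$, and an automorphism $\sigma$ of finite order $m\ge1$ preserving $\omega$ and $\Omega$, with the following properties.

(1) Outside a compact set, $V$ is identified with $(0,\infty)\times\Sp^1\times S$, with coordinates $(t,\vartheta,x)$, where $(S,\omega^I,\omega^J,\omega^K)$ is a hyperk\"ahler K3 surface. The forms $\omega,\Omega$ converge exponentially, with all derivatives, to
\begin{equation}\label{eq-cylinder}
\omega_\infty=dt\wedge d\vartheta+\omega^I,\qquad\Omega_\infty=(d\vartheta-i\,dt)\wedge(\omega^J+i\omega^K),
\end{equation}
and $\sigma(t,\vartheta,x)=(t,\vartheta+2\pi/m,x)$.

(2) Each node is fixed by $\sigma$. It has a holomorphic chart, modelled on $(C,0)$, in which $\sigma$ is linear and $|\nabla^j(\omega-\omega_C)|+|\nabla^j(\Omega-\Omega_C)|=O(r^{\nu-j})$ for some $\nu>0$ and all $j\ge0$.

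(3) At each node the linear map $\sigma$ exchanges the two rulings and does not have $1$ as an eigenvalue.
\end{definition}

The usual smooth building blocks are symmetric blocks with $m=1$. Smooth blocks with $m>1$ are used in extra-twisted connected sums, where one divides by the symmetry, and examples in weighted projective spaces are given in \cite{GNZ}. We do not take a quotient. Our nodal examples come from the sextic double solids
\[y^2=f_6(x_0,x_1,x_2)+x_3^4\,q(x_0,x_1,x_2),\qquad\sigma:x_3\mapsto-ix_3.\]
Their metrics are provided by Chen's existence theorem.

\begin{theorem}\label{thm-block}
Let $(S,\omega^I,\omega^J,\omega^K)$ be a hyperk\"ahler K3 surface with $[\omega^I]=3H$, where $H$ is an integral class and $H^2=2$. Then it is the K3 surface at infinity of a symmetric block $V$ with exactly one node, with $m=4$ and with $V^{\reg}$ simply connected.
\end{theorem}

Two blocks $V_\pm$ are said to \emph{match} if there is a diffeomorphism $\mathsf{h}:S_+\to S_-$ with $\mathsf{h}^*(\omega^J_-,\omega^I_-,-\omega^K_-)=(\omega^I_+,\omega^J_+,\omega^K_+)$. The symmetries act trivially on $S_\pm$, so they put no condition on $\mathsf{h}$.

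\begin{proposition}\label{prop-matching}
(1) Let $\mathcal{Y}$ be a deformation family of smooth Fano threefolds with base point free anticanonical system. Then some block from Theorem \ref{thm-block} matches a smooth simply connected block obtained from a member of $\mathcal{Y}$.

(2) There are two blocks from Theorem \ref{thm-block} which match each other.
\end{proposition}

The hypothesis in (1) holds for all but two of the 105 families \cite{IP}.

Let $V_\pm$ be matching symmetric blocks. Integration from $t=\infty$ gives $\omega_\pm=\omega_{\infty,\pm}+d\varrho_\pm$ and $\Omega_\pm=\Omega_{\infty,\pm}+d\varsigma_\pm$ on the ends, with $\sigma_\pm$-invariant and exponentially decaying $\varrho_\pm,\varsigma_\pm$. Cutting off these primitives gives closed invariant forms $\omega_{T,\pm},\Omega_{T,\pm}$ which equal $\omega_\pm,\Omega_\pm$ for $t_\pm\le T-1$ and equal \eqref{eq-cylinder} for $t_\pm\ge T$. Truncate $\Sp^1\times V_\pm$ at $t_\pm=T+1$ and identify the regions $T<t_\pm<T+1$ by
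\[(\theta_-,t_-,\vartheta_-,x_-)=(\vartheta_+,2T+1-t_+,\theta_+,\mathsf{h}(x_+)).\]
As in \cite{CHNP2,Chen}, the result is a compact space $M_T$. Its singular set $\Sigma$ has one circle for each node. For large $T$ it carries a closed G$_2$ structure and a closed 4-form
\begin{equation}\label{eq-glued}
\begin{split}
\varphi_T&=d\theta_\pm\wedge\omega_{T,\pm}+\Rea\Omega_{T,\pm},\\
\psi_T&=\tfrac12\omega_{T,\pm}^2-d\theta_\pm\wedge\Ima\Omega_{T,\pm}.
\end{split}
\end{equation}
The map $\mathrm{id}\times\sigma_+$ extends over $\Sp^1\times V_-$ as the rotation of $\theta_-$ by $2\pi/m_+$, and similarly for $\sigma_-$. So the group $G=\Z_{m_+}\times\Z_{m_-}$ acts on $M_T$ preserving $\varphi_T$ and $\psi_T$.

\begin{theorem}[Singular twisted connected sum]\label{thm-gluing}
Let $V_\pm$ be matching symmetric blocks. There are $\delta,\mu>0$ such that, for all large $T$, there is a $G$-invariant torsion-free G$_2$ structure $\varphi$ on $M_T^{\reg}$ with $|\varphi-\varphi_T|\le e^{-\delta T}$ which has nodal singularities along $\Sigma$ with rate $\mu$. If both $V_\pm^{\reg}$ are simply connected, then so is $M_T^{\reg}$, and the holonomy group of $\varphi$ is G$_2$.
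\end{theorem}

Theorem \ref{thm-main} follows at once from Theorem \ref{thm-block}, Proposition \ref{prop-matching} and Theorem \ref{thm-gluing}.

The proof of Theorem \ref{thm-gluing} does not use the edge calculus. We show that the $L^2$ projection onto exact 3-forms satisfies a Schauder estimate up to the singular circles. The method is Campanato's iteration \cite{Campanato}; scalar estimates of this kind on spaces with cone angles appear in \cite{Donaldson,deBorbonEdwards}. The nonlinear equation is a variant of Joyce's (Theorems 10.3.7 and 11.6.1 of \cite{JoyceBook}). One difficulty survives the symmetry. The cone has holomorphic automorphisms which are not isometries, and they give critical modes of rate zero. We change Joyce's gauge at quadratic order so that these modes integrate to exact solutions, and then use integrability as in \cite{AllardAlmgren,CheegerTian}.

Theorem \ref{thm-gluing} says nothing about nodes without the symmetry, such as those of the quartic in \cite{Chen}. Nor does it address the conjecture of Donaldson and Witten, recorded there, on replacing the circles by isolated conical singularities.

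Section 2 collects the results that we quote. Sections 3 and 4 contain the proofs of Theorem \ref{thm-block} and Proposition \ref{prop-matching}. Section 5 classifies the relevant invariant forms on the cone, Section 6 proves the Schauder estimate, and Section 7 proves Theorem \ref{thm-gluing}.

\section{Preliminaries}

We write $a\lesssim b$ if $a$ is at most a constant times $b$. Such constants never depend on $T$.

For a G$_2$ structure $\varphi$ let $\Theta(\varphi)=*_\varphi\varphi$. The structure is torsion-free if $d\varphi=d\Theta(\varphi)=0$. Let $\pi_k$ be the projection of forms onto the G$_2$-irreducible summand of rank $k$. The following facts can be found in Chapter 10 of \cite{JoyceBook} and in \cite{Bryant}.

\begin{proposition}\label{prop-G2}
(1) The derivative of $\Theta$ at $\varphi$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$. The derivative of $\vol_\varphi$ in the direction $\gamma$ is $\frac13\langle\gamma,\varphi\rangle\vol_\varphi$. Moreover $\Lambda^3_7=\{X\lrcorner\Theta(\varphi)\}$ and $\Lambda^4_7=\Lambda^1\wedge\varphi$.

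(2) If $d\varphi=0$, then $\pi_7\,d\Theta(\varphi)=0$.

(3) There is a universal constant $c$ such that, for a 1-form $\beta$ and a 2-form $\eta$,
\begin{gather*}
|\beta\wedge*\varphi+\pi_7\eta\wedge\varphi|^2\vol=(3|\beta|^2+4|\pi_7\eta|^2)\vol+c\,\beta\wedge\eta\wedge*\varphi,\\
\eta\wedge\eta\wedge\varphi=(3|\pi_7\eta|^2-|\eta|^2)\vol.
\end{gather*}

(4) A torsion-free G$_2$ structure on a simply connected manifold, complete or not, has holonomy G$_2$ unless there is a nonzero parallel 1-form.
\end{proposition}

A Calabi-Yau structure on a threefold is a K\"ahler form $\omega$ and a holomorphic 3-form $\Omega$ with $\omega^3/6=\frac i8\Omega\wedge\bar\Omega$. On $C^*=C\setminus\{0\}$ we use the structure of \cite{CandelasdelaOssa},
\[\omega_C=\tfrac i2\partial\bar\partial r^2,\qquad r=\mathrm{const}\cdot|z|^{2/3},\qquad\Omega_C=\frac{dz_1\wedge dz_2\wedge dz_3}{z_4}.\]
Its holonomy group is $\mathrm{SU}(3)$. The link $F=\{r=1\}\cong\Sp^2\times\Sp^3$ has $\mathrm{Ric}=4g_F$. It is a circle bundle over the quadric $E=\mathbb{P}(C)$, and $H^2(F,\R)$ is spanned by the pull back of the difference of the two rulings. The linear automorphisms of $C$ form the group $\CC^*\cdot\mathrm{O}(4,\CC)$, and each of them multiplies $\Omega_C$ by a constant. A tensor on $C^*$ is \emph{homogeneous of rate $\lambda$} if it is $r^\lambda$ times a tensor that is parallel along the rays. Thus the functions $z_i$ have rate $3/2$.

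We need two existence theorems. The first is the three dimensional case of Theorem 1.1 of \cite{Chen}, with the asymptotic model specified at the beginning of Section 3 there.

\begin{theorem}[Chen]\label{thm-Chen}
Let $\mathcal{Z}\subset\CP^N\times\Delta$ be a flat family of projective threefolds $Z_s$ over a disc, with smooth total space and hyperplane bundle $L$. Let $f:\mathcal{Z}\to\CP^1$ be a morphism such that $(f,s)$ is a submersion along $f^{-1}(\infty)$. Put $S=Z_0\cap f^{-1}(\infty)$ and $V=Z_0\setminus S$. Suppose that $\mathcal{Z}\to\Delta$ is a submersion except at finitely many points of $V$, near which it is isomorphic to $\{\sum z_i^2=\epsilon(s)\}$ with $\epsilon(0)=0$. Let $\Omega_s$ be a holomorphic family of meromorphic 3-forms on the fibers, without zeros, whose only pole is a simple pole along $f^{-1}(\infty)$. Suppose that $\Omega_s$ is a holomorphic multiple of $dz_1dz_2dz_3/z_4$ near the nodes.

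Then $V^{\reg}$ has a Calabi-Yau structure $(\omega,\Omega)$, with $\omega\in c_1(L)|_V$ and $\Omega$ a constant multiple of $\Omega_0$, such that the following hold.

(1) In a smooth trivialization of $f$ near $S$, with $f=e^{t+i\vartheta}$, the pair $(\omega,\Omega)$ converges exponentially with all derivatives to \eqref{eq-cylinder}, where $\omega^I$ is the Ricci-flat K\"ahler form in $c_1(L)|_S$.

(2) Each node has a holomorphic chart in which $|\nabla^j(\omega-\omega_C)|=O(r^{\nu-j})$ for some $\nu>0$ and all $j\ge0$.
\end{theorem}

\begin{theorem}[\cite{HHN}, in the form of Theorem 3.4 of \cite{CHNP2}]\label{thm-HHN}
Let $Z$ be a compact K\"ahler threefold with a morphism to $\CP^1$ that has a smooth anticanonical K3 fiber $S$. Let $(\omega^I,\omega^J,\omega^K)$ be a hyperk\"ahler triple on $S$ such that $\omega^J+i\omega^K$ is holomorphic and $[\omega^I]$ is the restriction of a K\"ahler class of $Z$. Then $Z\setminus S$ has a Calabi-Yau structure which converges exponentially, with all derivatives, to \eqref{eq-cylinder}.
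\end{theorem}

\section{Asymptotically cylindrical Calabi-Yau threefolds with a symmetric node}

This section proves Theorem \ref{thm-block}. Give $S$ the complex structure for which $\omega^J+i\omega^K$ is holomorphic. Then $H$ is an integral K\"ahler class, so it is ample. By \cite{SaintDonat}, either $|H|$ is base point free, or $H=2E'+\Gamma$ with $E'$ elliptic, $\Gamma^2=-2$ and $E'\cdot\Gamma=1$. The second case gives $H\cdot\Gamma=0$, which is impossible. So $S$ is a double plane $y^2=f_6(x_0,x_1,x_2)$ branched over a smooth sextic. Choose the coordinates so that the line $x_0=0$ is transverse to the sextic.

For a general quadratic form $q(x_0,x_1,x_2)$ and small $s\in\CC$, let
\[X_s=\{y^2=f_6+x_3^4q+sx_3^6\}\subset\mathbb{P}(1,1,1,1,3).\]
The base locus of the linear system on $\CP^3$ spanned by $f_6$ and all the $x_3^4q$ consists of the curve $f_6=x_3=0$ and the point $[0:0:0:1]$. The branch surface of $X_0$ is smooth along this curve, because the sextic is smooth. By Bertini's theorem $X_0$ is smooth except at $o=[0:0:0:1:0]$.

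In the chart $x_3=1$, choose linear coordinates $x$ with $q=x^Tx$. Write $f_6=x^TB(x)x$, where $B$ is a symmetric matrix of quartic forms. In the local coordinates
\begin{equation}\label{eq-chart}
z=\big((1+B(x))^{1/2}x,\ iy\big)
\end{equation}
the family becomes $\sum z_i^2=-s$. So $o$ is a node, the total space is smooth, and $X_s$ is smooth for small $s\ne0$.

Let
\[Z_s=\{bx_0=ax_3\}\subset X_s\times\CP^1_{[a:b]},\qquad f=a/b.\]
This is the blow-up of $X_s$ along the smooth curve $x_0=x_3=0$, and $f^{-1}(\infty)=S$ is a smooth fiber. The bundle $L=\cO(3,1)$ is very ample on $\mathbb{P}(1,1,1,1,3)\times\CP^1$ and restricts to $3H$ on $S$. Since $K_{X_s}=\cO(-1)$, the form $\Omega_s=dx_0dx_1dx_2/y$ in the chart $x_3=1$ has no zeros and has a simple pole along $x_3=0$. Its pull back to $Z_s$ has divisor $-S$. So Theorem \ref{thm-Chen} gives a Calabi-Yau structure $(\omega,\Omega)$ on the smooth part of $V=Z_0\setminus S$. After multiplying $\Omega$ by a unit complex number, the triple at infinity is the given one.

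Let $\sigma$ be the automorphism of $Z_0$ induced by $x_3\mapsto-ix_3$. It fixes $S$ pointwise and $f\circ\sigma=if$. In the chart $x_3=1$ it is $(x,y)\mapsto(ix,-iy)$, so it preserves $\Omega$. Since $B(ix)=B(x)$, in the coordinates \eqref{eq-chart} it is the linear map
\[i\cdot\mathrm{diag}(1,1,1,-1).\]
A reflection exchanges the two rulings, so condition (3) of Definition \ref{def-block} holds.

We next make the charts of Theorem \ref{thm-Chen} equivariant. Parallel transport along the rays of the disc with coordinate $1/f$, for a $\sigma$-invariant Ehresmann connection, trivializes $f$ near $S$. In this trivialization $\sigma$ is $\vartheta\mapsto\vartheta+\pi/2$. Two smooth trivializations which are the identity on $S$ differ by $O(e^{-t})$ with all derivatives. So Theorem \ref{thm-Chen}(1) holds in this one.

At the node, let $P$ be the chart of Theorem \ref{thm-Chen}(2) and let $P_0$ be the chart \eqref{eq-chart}, both regarded as maps from $(C,0)$ to $V$. The germ $P_0^{-1}P$ extends to a biholomorphic germ of $(\CC^4,0)$, whose linear part $A_0$ preserves $C$. Put $P_1=P_0A_0$. Then $P^{-1}P_1(z)=z+O(|z|^2)$, so Theorem \ref{thm-Chen}(2) holds in the chart $P_1$ with rate $\min(\nu,3/2)$. In this chart $\sigma$ is linear, and it is conjugate to the map above by $A_0$. Also $P_1^*\Omega/\Omega_C$ is a holomorphic function of modulus one at $0$. After composing $P_1$ with a unit scalar, it is $1+O(r^{3/2})$.

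\begin{lemma}
$\sigma^*\omega=\omega$.
\end{lemma}

\begin{proof}
Let $\omega'=\sigma^*\omega$ and $\beta=\omega'-\omega$. The two metrics are uniformly equivalent and have the same volume form. The form $\beta$ decays exponentially, and it is exact on $V^{\reg}$ because $\sigma^*L\cong L$.

Every fiber of $f:V\to\CC$ is a double plane whose structure sheaf pushes forward to $\cO\oplus\cO(-3)$. Hence $R^1f_*\cO=0$ and $H^1(V,\cO)=0$. The node has depth three, so $H^1(V^{\reg},\cO)=0$ by Scheja's extension theorem \cite{Scheja}. Therefore $\beta=i\partial\bar\partial u$ for a smooth real function $u$ on $V^{\reg}$. For a large constant $c$ the functions $cr^2\pm u$ are plurisubharmonic on a punctured neighborhood of the node. As the node is a normal point, they are bounded above near it. So $u$ is bounded there.

On the end, let $\bar u$ be the average of $u$ over the fibers of $f$ with respect to $\omega_{FS}^2$. The fibers converge smoothly to $S$, so the Poisson equation on the fibers shows that $u-\bar u$ is bounded. The form $i\partial\bar\partial\bar u$ is a constant multiple of $f_*(\beta\wedge\omega_{FS}^2)$, which decays exponentially on the cylinder with coordinates $(t,\vartheta)$. So $\bar u$ is the sum of a bounded function and a harmonic function. By Laurent expansion,
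\[u=\Rea g(f)+c't+O(1)\]
for an entire function $g$ and a constant $c'$. Subtract $\Rea g(f)$ from $u$. After changing the sign of $u$ if necessary and adding a constant, we have $u\ge1$ on $V^{\reg}$ and $i\partial\bar\partial u=\pm\beta$.

The form $\Xi=\omega^2+\omega\wedge\omega'+\omega'^2$ is closed and comparable to $\omega^2$, and $i\partial\bar\partial u\wedge\Xi=0$. Multiply this equation by $\chi^2/u$, where $\chi\in C_c^\infty(V^{\reg})$, and integrate by parts. This gives
\[\int\chi^2|d\log u|^2\lesssim\int|d\chi|^2.\]
If $\chi$ cuts off in the regions $\epsilon<r<2\epsilon$ and $R<t<2R$, the right side is $O(\epsilon^4+R^{-1})$. So $u$ is constant.
\end{proof}

Thus $V$ is a symmetric block. It remains to compute $\pi_1(V^{\reg})$. Let $U\subset\CC$ be the set over which the fibers of $f$ are smooth. The complement of $f^{-1}(U)$ in $V^{\reg}$ is a divisor, so $\pi_1(f^{-1}(U))$ surjects onto $\pi_1(V^{\reg})$. An exceptional curve of the blow-up gives a section $\CC\to V^{\reg}$ of $f$. Since K3 surfaces are simply connected, $\pi_1(f^{-1}(U))$ is generated by loops in this section, and these loops are contractible in $V^{\reg}$. This proves Theorem \ref{thm-block}.

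\section{The matching problem for symmetric blocks}

This section proves Proposition \ref{prop-matching} by the orthogonal matching argument of \cite{Kovalev,CHNP2}. Let $\Lambda$ be the K3 lattice. Let $N$ be the Picard lattice of the family $\mathcal{Y}$, with the form $(a,b)\mapsto-K_Y\cdot a\cdot b$. It is even and has signature $(1,n-1)$, with $n\le10$ by the classification \cite{IP}. By Theorems 1.12.4 and 1.14.4 of \cite{Nikulin}, the orthogonal sum $N\oplus\Z H$ with $H^2=2$ embeds primitively in $\Lambda$, and the primitive embedding of $N$ is unique up to isometries of $\Lambda$. Let
\[D_N=\{[\Pi]\in\mathbb{P}(N^\perp\otimes\CC):\Pi^2=0,\ \Pi\cdot\bar\Pi>0\}.\]

\begin{proposition}[\cite{Beauville}; Proposition 6.9 of \cite{CHNP1}]\label{prop-generic}
There are a subset $U_{\mathcal{Y}}\subset D_N$, whose complement is a locally finite union of complex submanifolds of positive codimension, and a nonempty open subcone $\mathrm{Amp}_{\mathcal{Y}}$ of the positive cone of $N\otimes\R$, with the following property. For $[\Pi]\in U_{\mathcal{Y}}$ and $k\in\mathrm{Amp}_{\mathcal{Y}}$ there are $Y\in\mathcal{Y}$ and a marked smooth anticanonical K3 surface in $Y$ with period $[\Pi]$, on which $k$ is the restriction of a K\"ahler class of $Y$.
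\end{proposition}

Let $N'=(N\oplus\Z H)^\perp$, which has signature $(1,20-n)$. In the affine chart $\{[H-ik']:k'\in N'\otimes\CC\}$, the domain $D_N$ is an open subset of the quadric $k'^2=2$ and contains its real points. These form a nonempty totally real submanifold of maximal dimension. A complex submanifold of positive codimension meets it in a set of measure zero. So there is a real $k'$ with $k'^2=2$ and $[H-ik']\in U_{\mathcal{Y}}$.

Choose $k\in\mathrm{Amp}_{\mathcal{Y}}$ with $k^2=2$, and let $S_-\subset Y$ be given by Proposition \ref{prop-generic}. By Yau's theorem $S_-$ has a hyperk\"ahler triple with
\[([\omega^I_-],[\omega^J_-],[\omega^K_-])=(3k,3H,-3k').\]
Let $S_+$ be the same manifold with the triple $(\omega^J_-,\omega^I_-,-\omega^K_-)$. Theorem \ref{thm-block} applies to it and gives $V_+$.

Since $|-K_Y|$ is base point free, $S_-$ lies in a pencil with smooth base curve. Let $Z_-\subset Y\times\CP^1$ be the blow-up of this curve. The class $3k$ is the restriction to $S_-$ of a product K\"ahler class. So Theorem \ref{thm-HHN} makes $V_-=Z_-\setminus S_-$ a block which matches $V_+$. It is simply connected by the last paragraph of Section 3. This proves (1).

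For (2), take $\mathcal{Y}$ to be the family of smooth sextic double solids. Then $N$ is generated by a class of square 2, so $k$ is integral, and Theorem \ref{thm-block} applies to $S_-$ as well.

\section{Invariant harmonic forms on the nodal cone}

In this section $\sigma$ is a linear automorphism of $(C,\omega_C,\Omega_C)$ of finite order which satisfies condition (3) of Definition \ref{def-block}. By scaling, the linear map at each node of a symmetric block is of this kind. ``Invariant'' means $\sigma$-invariant, and we drop the subscript from $\omega_C,\Omega_C$. Condition (3) says that there is no nonzero invariant harmonic 2-form on $F$ and no nonzero invariant linear function on $\CC^4$. Let $\fa\subset\CC\oplus\mathfrak{so}(4,\CC)$ be the space of invariant linear vector fields on $C$, regarded as real vector fields. It is preserved by $J$ and contains $r\partial_r$.

Closely related classifications, without the symmetry, are in \cite{CheegerTian}, \cite{HeinSun}, \cite{FHN1} and Section 5 of \cite{Chen}. The endpoint rate 0 is essential for us, so we give direct proofs.

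\begin{lemma}\label{lem-rough}
Let $u$ be a homogeneous harmonic function or 1-form of rate $\lambda\in(-4,0]$. If $u$ is a function, it is constant. If $u$ is a 1-form, it is zero.
\end{lemma}

\begin{proof}
The cone is Ricci-flat, so $\nabla^*\nabla u=0$. Pairing with $u$ and integrating over $F$ gives $\int_F|\nabla^Fu|^2=\lambda(\lambda+4)\int_F|u|^2$, where $\nabla^F$ is the covariant derivative of the cone in the directions tangent to $F$. So either $u=0$, or $\lambda=0$ and $u$ is parallel. There is no nonzero parallel 1-form.
\end{proof}

\begin{lemma}\label{lem-two}
Let $\gamma\neq0$ be an invariant, closed and coclosed, homogeneous 2-form of rate $\lambda\in(-3,0]$. Then $\lambda=0$ and $\gamma=dX^\flat$ for a Killing field $X\in\fa$.
\end{lemma}

\begin{proof}
Write $\gamma=r^{\lambda+1}dr\wedge\alpha+r^{\lambda+2}\beta$ with forms $\alpha,\beta$ on $F$. The equations are
\[d_F\alpha=(\lambda+2)\beta,\quad d_F\beta=0,\quad d_F^*\alpha=0,\quad d_F^*\beta=(\lambda+4)\alpha.\]
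If $\alpha=0$, then $\beta$ is harmonic and invariant, so $\gamma=0$. Hence $\alpha$ is a coclosed eigenform with eigenvalue $(\lambda+2)(\lambda+4)\le8$. For coclosed 1-forms the Bochner formula reads
\[\langle\Delta_F\alpha,\alpha\rangle=8\|\alpha\|^2+\tfrac12\|L_{\alpha^\sharp}g_F\|^2.\]
So $\lambda=0$, the field $X=\frac12(r^2\alpha)^\sharp$ is Killing on the cone, and $\gamma=dX^\flat$. The only parallel 2-forms are the multiples of $\omega$, so $X$ preserves $\omega$ and is holomorphic. It commutes with dilations, so the holomorphic functions $X(z_i)$ are linear. Thus $X\in\fa$.
\end{proof}

\begin{lemma}\label{lem-vector}
Let $X$ be an invariant homogeneous vector field of rate $\lambda\in(-4,1]$ such that $X^\flat$ is harmonic. Then $X\in\fa$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-rough} we may assume $\lambda>0$. The field $JX$ satisfies the same hypotheses. The divergences of $X$ and $JX$ are harmonic of rate $\lambda-1$. So they are constant, and they vanish unless $\lambda=1$. After subtracting multiples of $r\partial_r$ and $Jr\partial_r$ from $X$, both vanish.

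Now $dX^\flat$ and $d(JX)^\flat$ are closed and coclosed. By Lemma \ref{lem-two} they equal $dX_1^\flat$ and $dX_2^\flat$ for Killing fields $X_1,X_2\in\fa$, which are zero unless $\lambda=1$. The forms $(JX_i)^\flat=X_i\lrcorner\omega$ are closed. So for $X'=X-X_1+JX_2$, the $(1,0)$-form $X'^\flat+i(JX')^\flat$ is closed. It is the differential of an invariant homogeneous holomorphic function of rate $\lambda+1\in(1,2]$. A polynomial of degree $k$ has rate $3k/2$. So this function is linear, and therefore zero. Hence $X'=0$.
\end{proof}

\begin{proposition}\label{prop-three}
Let $\gamma$ be an invariant, closed and coclosed, homogeneous 3-form of rate $\lambda\in(-3,0]$. Then $\gamma$ is a constant linear combination of $\Rea\Omega$ and $\Ima\Omega$.
\end{proposition}

\begin{proof}
After complexifying and conjugating, we may assume $*\gamma=i\gamma$. Then $\gamma$ is the sum of a primitive $(2,1)$-form, a form $u\bar\Omega$, and a form $\omega\wedge\alpha$ with $\alpha$ of type $(0,1)$. Each summand is harmonic. By Lemma \ref{lem-rough}, $u$ is constant and $\alpha=0$. So it suffices to prove that $\gamma=0$ when $\gamma$ is primitive of type $(2,1)$.

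Let $Z=(r\partial_r)^{1,0}=\frac32\sum z_i\partial_{z_i}$, and consider the $(2,0)$-form $\eta=\bar Z\lrcorner\gamma$. The flows of $r\partial_r$ and $Jr\partial_r$ are holomorphic homotheties. So $d\eta=L_{\bar Z}\gamma$ is coclosed and of type $(2,1)$. Hence $\bar\partial^*\bar\partial\eta=0$, and $\eta$ is harmonic. Write $\eta=X\lrcorner\Omega$ with $X$ real. Then $X$ has rate $\lambda+1$ and satisfies the hypotheses of Lemma \ref{lem-vector}, so $\eta$ is holomorphic. For every $\chi\in C_c^\infty(0,\infty)$ it follows that
\[0=\int\langle\gamma,\bar\partial(\chi(r)\eta)\rangle=\int\chi'(r)\langle\gamma,\bar\partial r\wedge\eta\rangle=\int\chi'(r)r^{-1}|\eta|^2.\]
The last integral is $\int_F|\eta|^2\cdot\int_0^\infty\chi'(r)r^{2\lambda+6}dr$, and $2\lambda+6\ne0$. So $\eta=0$.

Consequently $L_{\bar Z}\gamma=0$ and $L_Z\gamma=(\lambda+3)\gamma$. Put $\zeta=\partial\log r^2$ and $\tau=Z\lrcorner\gamma$. Then $\gamma=\zeta\wedge\tau+\gamma'$, where $\tau$ and $\gamma'$ are horizontal, that is, annihilated by $Z$ and $\bar Z$. Since $\gamma$ is primitive, $\tau$ and $\gamma'$ are primitive on the horizontal space. This space has complex dimension two, so $\gamma'=0$. The identity $d\tau=L_Z\gamma$ now says that
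\[\bar\partial\tau=0,\qquad\partial(r^{-2(\lambda+3)}\tau)=0.\]

Suppose $\tau\ne0$. We have $L_Z\tau=(\lambda+3)\tau$ and $L_{\bar Z}\tau=0$. So $k=\frac23(\lambda+3)$ is a positive integer, and $\tau$ is a $(1,1)$-form on $E=\CP^1\times\CP^1$ with values in $\cO(k,k)$. Up to a constant, $r^{-2(\lambda+3)}$ is the Fubini-Study metric $|z|^{-2k}$ of this bundle. Thus $\tau$ is primitive and closed for the Chern connection. By the K\"ahler identities it is $\bar\partial$-harmonic. But for $k\ge1$ the K\"unneth formula gives
\[H^1(E,\Omega^1_E(k,k))=H^1(\cO(k-2,k))\oplus H^1(\cO(k,k-2))=0.\]
This contradiction shows that $\gamma=0$.
\end{proof}

Write a 3-form on $\R\times C^*$ as $h=d\theta\wedge h_2+h_3$, and let $D=d_C+d_C^*$. By a direct computation, $h$ is closed and coclosed if and only if
\begin{equation}\label{eq-split}
Dh_2=\partial_\theta h_3,\qquad Dh_3=\partial_\theta h_2.
\end{equation}
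Let $\cK$ be the space of invariant solutions which are independent of $\theta$ and homogeneous of rate 0.

\begin{corollary}\label{cor-kernel}
(1) An invariant, closed and coclosed, homogeneous 2-form or 3-form on $C^*$ with rate in $(-3,0)$ is zero.

(2) Every element of $\cK$ is the Lie derivative of $\varphi_0$ along $b\theta\partial_\theta+A$ for some $(b,A)\in\R\oplus\fa$.
\end{corollary}

\begin{proof}
Part (1) is contained in Lemma \ref{lem-two} and Proposition \ref{prop-three}. They also show that $\cK$ is spanned by $\Rea\Omega$, $\Ima\Omega$ and the forms $d\theta\wedge dX^\flat$, with $X\in\fa$ Killing. The Lie derivatives along $\theta\partial_\theta$, $r\partial_r$ and $Jr\partial_r$ span the same space as $d\theta\wedge\omega$, $\Rea\Omega$ and $\Ima\Omega$. Modulo this space, $L_{JX}\varphi_0=-d\theta\wedge dX^\flat$.
\end{proof}

\section{A Schauder estimate along the singular circles}

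We first work on $\R\times C^*$ with the product metric $g_0$. For a point $p$ of the singular line, put
\[d_p=\max(|\theta-\theta(p)|,r),\qquad B_R=B_R(p)=\{d_p<R,\ r>0\},\]
and let $\av{h}{R}=R^{-7/2}\|h\|_{L^2(B_R)}$. All differential equations are imposed on the smooth part only.

Identify forms on $C^*$ along the rays by parallel transport. Then
\[D=\mathrm{cl}(dr)\,(\partial_r-r^{-1}D_F),\]
where $\mathrm{cl}$ is Clifford multiplication and $D_F$ is a self-adjoint first order elliptic operator on $\Lambda^*T^*C|_F$. Its eigenvalues are the rates of the homogeneous solutions of $Du=0$. Put
\[\|u\|_{\delta,R}^2=\int_0^Rr^{-2\delta}\|u(r)\|^2_{L^2(F)}\frac{dr}r.\]
For $\delta=-3$ this is the $L^2$ norm. The next lemma is a simple case of the theory in \cite{LockhartMcOwen}.

\begin{lemma}\label{lem-ode}
Suppose that $\delta>-3$ is not an eigenvalue of $D_F$. Let $u$ be a smooth $L^2$ form on $C^*\cap\{r<R\}$ with $\|Du\|_{\delta-1,R}<\infty$. Then $u=\sum_{-3<\lambda<\delta}r^\lambda u_\lambda+u'$, where $D_Fu_\lambda=\lambda u_\lambda$ and
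\[\sum\|u_\lambda\|_{L^2(F)}+\|u'\|_{\delta,R/2}\lesssim\|u\|_{-3,R}+\|Du\|_{\delta-1,R}.\]
The constant depends on $\delta$ and $R$. If $u$ is invariant and of pure degree, then so is each $r^\lambda u_\lambda$, which is therefore closed and coclosed.
\end{lemma}

\begin{proof}
Cut $u$ off between $R/2$ and $R$, and expand it in eigenforms of $D_F$. Each coefficient solves an equation $(r\partial_r-\lambda)y=w$ with $w\in r^\delta L^2(dr/r)$. Let
\[y'=-r^\lambda\int_r^\infty s^{-\lambda}w\,\frac{ds}s\quad(\lambda>\delta),\qquad y'=r^\lambda\int_0^rs^{-\lambda}w\,\frac{ds}s\quad(\lambda<\delta).\]
By Young's inequality the norm of $y'$ in $r^\delta L^2(dr/r)$ is at most $|\lambda-\delta|^{-1}$ times that of $w$. The difference $y-y'$ is a multiple of $r^\lambda$. It is zero for $\lambda>\delta$, because $y$ and $y'$ vanish for $r>R$. It is zero for $\lambda\le-3$, because $u\in L^2$. The finitely many remaining coefficients are bounded by the norms of $y$ and $y'$. The last assertion follows from the uniqueness of the expansion.
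\end{proof}

Fix $\kappa\in(0,1)$ such that $D_F$ has no eigenvalue in $(0,\kappa]\cup\{\kappa-1,\kappa-2,\kappa-3\}$. Without invariance the following proposition is false, as the form $d\theta\wedge\phi$ shows.

\begin{proposition}\label{prop-decay}
There is a constant $c_0$ such that every invariant, closed and coclosed 3-form $h\in L^2(B_R)$ satisfies
\[\inf_{k\in\cK}\av{h-k}{\tau R}\le c_0\tau^\kappa\av{h}{R}\qquad\text{for }0<\tau<1.\]
\end{proposition}

\begin{proof}
By scaling, assume $R=1$ and $\theta(p)=0$. The form $h$ is smooth on $B_1$.

\emph{Step 1.} Suppose that $\partial_\theta^jh\in L^2(B_{R'})$ for $j\le5$. By the Sobolev inequality in $\theta$, the forms $\partial_\theta^jh$ with $j\le4$ are uniformly in $L^2$ on the slices $\{\theta\}\times\{r<R'\}$. They all satisfy \eqref{eq-split}. On each slice, apply Lemma \ref{lem-ode} to the two components of $\partial_\theta^jh$ with $\delta=\kappa-j$, successively for $j=3,2,1,0$. The hypothesis on $Du$ holds for $j=3$ because $\kappa-4<-3$, and afterwards it is the conclusion of the preceding step. By Corollary \ref{cor-kernel}(1), no homogeneous term occurs for $j\ge1$, and for $j=0$ only a term $k(\theta)\in\cK$ occurs. So for $|\theta|<R'$,
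\begin{equation}\label{eq-slice}
|k(\theta)|+\|h(\theta)-k(\theta)\|_{\kappa,R'/16}+\|\partial_\theta h(\theta)\|_{\kappa-1,R'/16}\lesssim\sum_{j\le5}\|\partial_\theta^jh\|_{L^2(B_{R'})}.
\end{equation}

\emph{Step 2.} We claim that
\begin{equation}\label{eq-cacc}
\sum_{j\le5}\|\partial_\theta^jh\|_{L^2(B_{1/2})}\lesssim\|h\|_{L^2(B_{3/4})}.
\end{equation}
By mollifying in $\theta$ and passing to the limit, it suffices to prove this when all $\theta$-derivatives of $h$ lie in $L^2(B_{3/4})$. Then \eqref{eq-slice} gives $\|h\|_{L^2(B_{3/4}\cap\{r<2\epsilon\})}=O(\epsilon^3)$.

Since $\Delta=\Delta_C-\partial_\theta^2$, a form $u$ with compact support in $\R\times C^*$ satisfies $\|\partial_\theta u\|_{L^2}\le\|(d+d^*)u\|_{L^2}$. Take $u=\chi\chi_\epsilon h$, where $\chi$ is a cut-off function supported in $\{d_p<3/4\}$, and $\chi_\epsilon(r)$ vanishes for $r<\epsilon$ and equals 1 for $r>2\epsilon$. The term containing $d\chi_\epsilon$ is $O(\epsilon^2)$. So $\|\chi\partial_\theta h\|_{L^2}\le\||d\chi|h\|_{L^2}$. Applying this also to the $\theta$-derivatives of $h$, with nested cut-off functions, proves \eqref{eq-cacc}.

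\emph{Step 3.} Let $|\theta|<\tau\le1/32$. By \eqref{eq-slice} with $R'=1/2$ and \eqref{eq-cacc}, the $L^2$ norms over $C^*\cap\{r<\tau\}$ satisfy
\[\|h(\theta)-k(0)\|\le\|h(0)-k(0)\|+\tau\sup_{|\theta'|<\tau}\|\partial_\theta h(\theta')\|\lesssim\tau^{\kappa+3}\|h\|_{L^2(B_1)}.\]
Integration in $\theta$ gives the result. For $\tau>1/32$ take $k=0$.
\end{proof}

We now define the function spaces. Fix a small $r_0<1$ such that the charts of Definition \ref{def-block}(2) cover $\{r<4r_0\}$. Let $\rho$ be the function on $M_T^{\reg}$ which equals $r$ where $r\le r_0$ and equals $r_0$ elsewhere. On $\R\times C^*$ let $\rho=r$. Let $g$ be the metric of $\varphi_T$. There is a small $\iota>0$ such that the balls of radius $2\iota\rho(x)$ about $x$, rescaled by $\rho(x)^{-1}$, have bounded geometry uniformly in $x$ and $T$. For a form $\gamma$ put
\[|\gamma|_x=\sup|\gamma|+\rho(x)\sup|\nabla\gamma|+\rho(x)^{3/2}[\nabla\gamma]_{C^{0,1/2}},\]
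taken over the ball of radius $\iota\rho(x)$. Near $\Sigma$ we have $|\nabla^j(g-g_0)|=O(r^{\nu-j})$, so the two metrics give equivalent norms, and we use $g_0$ there.

For each singular circle, let $\cH$ be the Banach space of invariant $C^{1,1/2}_{\mathrm{loc}}$ 3-forms on $\R\times C^*$ which are independent of $\theta$ and homogeneous of rate 0. Its norm is $\|a\|=\sup_x|a|_x$. Let $\cH'\subset\cH$ be the sum of the subspace of closed forms and the subspace of coclosed forms. The intersection of these two subspaces is $\cK$.

\begin{lemma}\label{lem-H}
$\cH'$ is closed and has finite codimension in $\cH$. Every $a\in\cH'$ is a sum $a'+a''$ in $\cH$, with $a'$ closed, $a''$ coclosed and $\|a'\|+\|a''\|\lesssim\|a\|$.
\end{lemma}

\begin{proof}
On $\theta$-independent homogeneous 3-forms $\eta$ of rate 2, the Laplacian reduces to an elliptic operator on the compact manifold $F$. So the image of the invariant $C^{3,1/2}$ forms of this kind is closed and of finite codimension in $\cH$. It lies in $\cH'$, because $\Delta\eta=dd^*\eta+d^*d\eta$. This proves the first assertion. The second follows from the open mapping theorem.
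\end{proof}

Fix $0<\mu<\min(\kappa,\nu)$.

\begin{definition}
Let $\cX$ be the space of $G$-invariant $C^{1,1/2}_{\mathrm{loc}}$ 3-forms $\gamma$ on $M_T^{\reg}$ for which there are forms $\gamma_p\in\cH$, one for each $p\in\Sigma$, such that
\[\|\gamma\|=\sup_x|\gamma|_x+\sup_{p\in\Sigma}\ \sup_{x\in B_{r_0}(p)}d_p(x)^{-\mu}|\gamma-\gamma_p|_x<\infty.\]
We call $\gamma_p$ the \emph{trace} of $\gamma$ at $p$.
\end{definition}

The norm of an element of $\cH$ can be computed on any one of the sets $\{\theta=\theta(p),r=R\}$. Letting $R\to0$ shows that the trace is unique and that $\|\gamma_p\|\le\|\gamma\|$. So $\cX$ is a Banach space. Taking $R=|\theta(p)-\theta(p')|$ shows that on each circle
\begin{equation}\label{eq-holder}
\|\gamma_p-\gamma_{p'}\|\lesssim\|\gamma\|\,|\theta(p)-\theta(p')|^\mu.
\end{equation}

Let $P$ be the orthogonal projection of $L^2(M_T^{\reg},g)$ onto the closure of the space $dC_c^\infty(M_T^{\reg},\Lambda^2)$. It commutes with $G$. The form $\gamma=P\xi$ satisfies
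\begin{equation}\label{eq-linear}
d\gamma=0,\qquad d*_g(\gamma-\xi)=0.
\end{equation}

\begin{theorem}\label{thm-Schauder}
Let $\xi\in\cX$, and suppose that $\xi_p\in\cH'$ for all $p\in\Sigma$. Then $\gamma=P\xi$ lies in $\cX$ and $\|\gamma\|\lesssim T^{1/2}\|\xi\|$. For each $p$, the form $\gamma_p$ is closed and $\gamma_p-\xi_p$ is coclosed with respect to $g_0$.
\end{theorem}

\begin{proof}
Put $N=\|\gamma\|_{L^2}+\|\xi\|$. The volume of $M_T$ is $O(T)$, so $N\lesssim T^{1/2}\|\xi\|$. The interior Schauder estimate for $d+d^*$ gives $|\gamma|_x\lesssim N$ wherever $\rho(x)\ge r_0/2$.

\emph{Step 1: comparison with the model.} Fix $p\in\Sigma$. Write $\xi_p=a'+a''$ as in Lemma \ref{lem-H}, and put $u=\gamma-a'$. For $R\le r_0$, let $w$ be the $g_0$-orthogonal projection of $u|_{B_R}$ onto the closure of $dC_c^\infty(B_R,\Lambda^2)$. Then $h=u-w$ is invariant, closed and $g_0$-coclosed on $B_R$. Since $a''$ is $g_0$-orthogonal to $w$,
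\[\|w\|_{L^2}^2=\langle u-a'',w\rangle_{g_0}=\langle\gamma-\xi,w\rangle_{g_0}+\langle\xi-\xi_p,w\rangle_{g_0}.\]
By \eqref{eq-linear} we have $\langle\gamma-\xi,w\rangle_g=0$. Also $|g-g_0|\lesssim R^\nu$ on $B_R$. Hence
\begin{equation}\label{eq-w}
\av{w}{R}\lesssim R^\nu\av{u}{R}+NR^\mu.
\end{equation}

\emph{Step 2: iteration.} For $k\in\cK$ the number $|k|=\av{k}{R}$ does not depend on $R$. Let $k_R$ be the orthogonal projection of $u|_{B_R}$ onto $\cK$, and put $\cE(R)=\av{u-k_R}{R}$. The decomposition $u-k_R=(h-k_R)+w$ is orthogonal, so $\av{h-k_R}{R}\le\cE(R)$. Proposition \ref{prop-decay}, applied to $h-k_R$, gives
\[\cE(\tau R)\le c_0\tau^\kappa\cE(R)+\tau^{-7/2}\av{w}{R}.\]
Moreover $|k_{\tau R}-k_R|\le\tau^{-7/2}\cE(R)$.

Fix $\tau$ with $c_0\tau^\kappa\le\frac12\tau^\mu$. Put $R_i=\tau^ir_0$, $x_i=R_i^{-\mu}\cE(R_i)$ and $y_i=|k_{R_i}|$. By \eqref{eq-w} there is a constant $c_1$ with
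\[x_{i+1}\le\tfrac12x_i+c_1R_i^{\nu-\mu}(x_i+y_i)+c_1N,\qquad y_{i+1}\le y_i+c_1R_i^\mu x_i.\]
So $m_i=\max(x_i,y_i,2c_1N)$ satisfies
\[m_{i+1}\le(1+2c_1R_i^{\nu-\mu}+c_1R_i^\mu)\,m_i.\]
The product of these factors converges, so $m_i\lesssim m_0\lesssim N$. It follows that $k_{R_i}$ converges to some $k\in\cK$, with $|k-k_{R_i}|\lesssim NR_i^\mu$. Define $\gamma_p=a'+k$. This form is closed, $\gamma_p-\xi_p=k-a''$ is coclosed, and
\begin{equation}\label{eq-campanato}
\|\gamma_p\|\lesssim N,\qquad\av{\gamma-\gamma_p}{R}\lesssim NR^\mu\quad\text{for }R\le r_0.
\end{equation}

\emph{Step 3: pointwise estimates.} The form $\gamma-\gamma_p$ is closed, and
\[d*_g(\gamma-\gamma_p)=d\big(*_g(\xi-\xi_p)+(*_g-*_{g_0})(\xi_p-\gamma_p)\big).\]
The norm $|\cdot|_x$ of the form in parentheses on the right is $O(Nd_p(x)^\mu)$. So the rescaled interior Schauder estimate and \eqref{eq-campanato} give
\begin{equation}\label{eq-nontangential}
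|\gamma-\gamma_p|_x\lesssim Nr(x)^\mu\qquad\text{if }d_p(x)=r(x)\le r_0/2.
\end{equation}
If $|\theta(p)-\theta(p')|=R\le r_0/2$, then \eqref{eq-nontangential} applies to both $p$ and $p'$ on the set $\{\theta=\theta(p),r=R\}$. Hence $\|\gamma_p-\gamma_{p'}\|\lesssim NR^\mu$. For larger $R$ this follows from \eqref{eq-campanato}. Finally, let $x\in B_{r_0}(p)$ with $r(x)\le r_0/2$, and let $p'$ be the point of the circle with $\theta(p')=\theta(x)$. Then
\[|\gamma-\gamma_p|_x\le|\gamma-\gamma_{p'}|_x+\|\gamma_{p'}-\gamma_p\|\lesssim Nd_p(x)^\mu.\]
Together with the interior estimate, this gives $\|\gamma\|\lesssim N$.
\end{proof}

The hypothesis on the traces can be arranged by a bounded correction. Choose a basis $a_1,\dots,a_l$ of a complement of $\cH'$ in $\cH$, and let $\ob$ be the projection onto this complement along $\cH'$. Fix an even function $\varpi\in C_c^\infty(-1,1)$ with integral 1. For a function $u(\theta)$ put
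\begin{equation}\label{eq-mollify}
\tilde u(\theta,r)=\int u(\theta+rs)\varpi(s)\,ds.
\end{equation}
If $\|u\|_{C^{0,\mu}}\le1$, then $|\tilde u-u(\theta(p))|\lesssim d_p^\mu$, and the derivatives of $\tilde u$ of order $j\ge1$ are $O(r^{\mu-j})$. For $\xi\in\cX$ write $\ob\xi_p=\sum u_i(\theta(p))a_i$, and define near each circle
\[\cR\xi=\chi(r)\sum\tilde u_i(\theta,r)\,a_i,\]
where $\chi$ equals 1 near 0 and is supported in $[0,r_0)$. By \eqref{eq-holder}, $\cR$ is a bounded linear operator on $\cX$, uniformly in $T$. It preserves $G$-invariance because $G$ acts near each circle by powers of $\sigma$ and translations of $\theta$. By construction,
\begin{equation}\label{eq-R}
(\cR\xi)_p=\ob\xi_p,\qquad\text{and}\qquad\cR\xi=0\ \text{ if }\ \ob\xi_p=0\text{ for all }p.
\end{equation}
Hence $P(1-\cR)$ is defined on all of $\cX$ and has norm $O(T^{1/2})$.

\section{The singular twisted connected sum construction}

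This section proves Theorem \ref{thm-gluing}. For a G$_2$ structure $\varphi$ and a small 3-form $\gamma$, define a function $v(\gamma)$, a 1-form $\alpha(\gamma)$ and a 3-form $Q_\varphi(\gamma)$ by
\begin{gather}
\vol_{\varphi+\gamma}=(1+v(\gamma))\vol_\varphi,\qquad\alpha(\gamma)\wedge\varphi=2*\pi_7\gamma,\notag\\
\Theta(\varphi+\gamma)=(1+v(\gamma))\Theta(\varphi)+\alpha(\gamma)\wedge\varphi-*\big(\gamma-Q_\varphi(\gamma)\big).\label{eq-Q}
\end{gather}
Here $*$ and $\pi_7$ are those of $\varphi$. To first order $v(\gamma)\varphi=\frac73\pi_1\gamma$. So by Proposition \ref{prop-G2}(1), $Q_\varphi(\gamma)$ vanishes to second order at $\gamma=0$. Joyce's equation uses the linearization of $v$ in place of $v$. The volume ratio itself is what makes Lemma \ref{lem-integrable} below work.

Write $Q=Q_{\varphi_T}$ and $Q_0=Q_{\varphi_0}$. For small $\gamma,\gamma'\in\cX$ we have $Q(\gamma)\in\cX$, and
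\begin{equation}\label{eq-quadratic}
Q(\gamma)_p=Q_0(\gamma_p),\qquad\|Q(\gamma)-Q(\gamma')\|\lesssim(\|\gamma\|+\|\gamma'\|)\|\gamma-\gamma'\|.
\end{equation}
Indeed, by Taylor's formula $Q_\varphi(\gamma)-Q_\varphi(\gamma')$ is a sum of two terms, bilinear in $(\gamma,\gamma-\gamma')$ and in $(\gamma',\gamma-\gamma')$, whose coefficients are universal smooth functions of $(\varphi,\gamma,\gamma')$. Compare this expression for $(\varphi_T,\gamma,\gamma')$ with the one for $(\varphi_0,\gamma_p,\gamma_p')$. Then \eqref{eq-quadratic} follows from the product rule for the norms $|\cdot|_x$ and the bound $|\varphi_T-\varphi_0|_x\lesssim d_p(x)^\mu$. The same inequality holds for $Q_0$ on $\cH$.

For $w=(b,A)\in\R\oplus\fa$ let
\[\Phi_w(\theta,z)=(e^b\theta,e^Az),\qquad a(w)=\Phi_w^*\varphi_0-\varphi_0\in\cH.\]

\begin{lemma}\label{lem-integrable}
There is a smooth map $\mathsf{w}$ from a neighborhood of $0$ in $\cH$ to $\R\oplus\fa$, with $\mathsf{w}(0)=0$, which has the following property. If $a\in\cH$ is small and
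\begin{equation}\label{eq-model}
da=0,\qquad d^*\big(a-(1-\ob)Q_0(a)\big)=0,
\end{equation}
then $a=a(\mathsf{w}(a))$ and $\ob Q_0(a)=0$.
\end{lemma}

\begin{proof}
We have $\Phi_w^*\varphi_0=e^bd\theta\wedge(e^A)^*\omega_C+\Rea(c\,\Omega_C)$ for a complex constant $c$. So $v(a(w))=e^b|c|^2-1$ is constant. The space $\Lambda^3_7$ of $\varphi_0$ is spanned by $\Ima\Omega_C$ and the forms $X\lrcorner\frac12\omega_C^2+d\theta\wedge(X\lrcorner\Ima\Omega_C)$, with $X$ tangent to $C$. It is orthogonal to $\Rea\Omega_C$ and to $d\theta\wedge\Lambda^{1,1}$. Hence $\pi_7a(w)$ is a constant multiple of $\Ima\Omega_C$, and $\alpha(a(w))$ is parallel.

Both $\varphi_0$ and $\Phi_w^*\varphi_0$ are torsion-free. So \eqref{eq-Q} shows that $a(w)-Q_0(a(w))$ is coclosed. Since $a(w)$ is closed, $Q_0(a(w))\in\cH'$. Thus $\ob Q_0(a(w))=0$, and $a(w)$ solves \eqref{eq-model}.

It also follows that the derivative of $w\mapsto a(w)$ at 0 takes values in $\cK$. By Corollary \ref{cor-kernel}(2) it is onto $\cK$. Choose a subspace $W\subset\R\oplus\fa$ which it maps isomorphically to $\cK$, and a bounded projection $\Pi:\cH\to\cK$. By the inverse function theorem, the equation $\Pi a(w)=\Pi a$ has a unique small solution $w=\mathsf{w}(a)\in W$, which depends smoothly on $a$.

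Let $a$ be a small solution of \eqref{eq-model}, and let $\hat a=a(\mathsf{w}(a))$. By Lemma \ref{lem-H}, write
\[(1-\ob)(Q_0(a)-Q_0(\hat a))=a'+a''.\]
Then $a-\hat a-a'$ is closed and coclosed. So it equals its image under $\Pi$, which is $-\Pi a'$. Therefore
\[\|a-\hat a\|\lesssim\|a'\|\lesssim(\|a\|+\|\hat a\|)\|a-\hat a\|,\]
and $a=\hat a$ if $a$ is small enough.
\end{proof}

Define a 3-form $e$ on $M_T^{\reg}$ by $*e=\Theta(\varphi_T)-\psi_T$, with $\psi_T$ as in \eqref{eq-glued}. It is $G$-invariant and is supported where $T-1\le t_\pm\le T$. For some $\delta>0$, it is $O(e^{-2\delta T})$ together with all its derivatives.

\begin{proposition}\label{prop-solve}
For large $T$ there is a smooth $\gamma\in\cX$ with $\|\gamma\|\le e^{-\delta T}$ and
\begin{equation}\label{eq-main}
d\gamma=0,\qquad d*\big(\gamma-(1+v(\gamma))e-Q(\gamma)\big)=0.
\end{equation}
On each singular circle $\gamma_p=a(w(\theta(p)))$, where $\|w\|_{C^{0,\mu}}\lesssim e^{-\delta T}$. If $\theta(x)=\theta(p)$, then
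\begin{equation}\label{eq-higher}
|\nabla^j(\gamma-\gamma_p)|(x)=O(r(x)^{\mu-j})\quad\text{for all }j\ge0,
\end{equation}
uniformly in $p$.
\end{proposition}

\begin{proof}
Let $\xi(\gamma)=(1+v(\gamma))e+Q(\gamma)$, and consider the map $\gamma\mapsto P(1-\cR)\xi(\gamma)$ on the closed ball of radius $e^{-\delta T}$ in $\cX$. By Theorem \ref{thm-Schauder} and \eqref{eq-quadratic}, its Lipschitz constant is $O(T^{1/2}e^{-\delta T})$. Its value at 0 has norm $O(T^{1/2}e^{-2\delta T})$. So for large $T$ it has a fixed point $\gamma$.

The form $e$ vanishes near $\Sigma$, so the trace of $(1-\cR)\xi(\gamma)$ at $p$ is $(1-\ob)Q_0(\gamma_p)$. By the last assertion of Theorem \ref{thm-Schauder}, $\gamma_p$ solves \eqref{eq-model}. Lemma \ref{lem-integrable} gives $\ob Q_0(\gamma_p)=0$ for every $p$. By \eqref{eq-R}, $\cR\xi(\gamma)=0$. Hence $\gamma=P\xi(\gamma)$, which implies \eqref{eq-main}. The assertion about $w$ follows from Lemma \ref{lem-integrable} and \eqref{eq-holder}.

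On each rescaled ball used to define $|\cdot|_x$, the system \eqref{eq-main} has the form
\[(d+d^*)\gamma+\mathcal{A}(\cdot,\gamma)\nabla\gamma=\mathcal{B}(\cdot,\gamma).\]
Here $\mathcal{A}$ and $\mathcal{B}$ are smooth with uniform bounds, and $\mathcal{A}(\cdot,\gamma)$ is small in $C^{1,1/2}$. So the Schauder estimates for $d+d^*$ persist. Difference quotients and induction show that $\gamma$ is smooth, with uniform bounds on all rescaled derivatives.

Near $\Sigma$, the form $\gamma_p$ solves the corresponding system for $\varphi_0$, whose coefficients differ from these by $O(r^\nu)$ in every $C^j$. Subtracting, $\gamma-\gamma_p$ solves a linear system with the same principal part. Its coefficients are bounded and its right side is $O(r^\nu)$, in every $C^j$. Since $|\gamma-\gamma_p|_x=O(r^\mu)$ when $\theta(x)=\theta(p)$, the Schauder estimates give \eqref{eq-higher}.
\end{proof}

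The next lemma follows the proof of Theorem 10.3.7 of \cite{JoyceBook}.

\begin{lemma}
For large $T$, the G$_2$ structure $\varphi=\varphi_T+\gamma$ is torsion-free.
\end{lemma}

\begin{proof}
It is closed. Write $v=v(\gamma)$ and $\alpha=\alpha(\gamma)$. Since $\psi_T$ is closed, \eqref{eq-Q} and \eqref{eq-main} give
\[d\Theta(\varphi)=dv\wedge\psi_T+d\alpha\wedge\varphi_T.\]
Let $\epsilon=\sup(|\gamma|+|e|)$. By Proposition \ref{prop-G2}(2), the projection $\pi_7$ defined by $\varphi$ annihilates the left side. It differs by $O(\epsilon)$ from the projection defined by $\varphi_T$, which we use from now on. So
\begin{equation}\label{eq-gauge}
|dv\wedge*\varphi_T+\pi_7(d\alpha)\wedge\varphi_T|\lesssim\epsilon(|dv|+|d\alpha|).
\end{equation}

Both $v$ and $\alpha$ are bounded, and their first derivatives are $O(\rho^{-1})$. The hypersurfaces $\{r=R\}$ have volume $O(R^5)$. So $dv$ and $d\alpha$ are in $L^2$, and Stokes' theorem gives
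\[\int d\alpha\wedge d\alpha\wedge\varphi_T=0,\qquad\int dv\wedge d\alpha\wedge\psi_T=0.\]
By Proposition \ref{prop-G2}(3), the first identity says that $\|d\alpha\|_{L^2}^2=3\|\pi_7d\alpha\|_{L^2}^2$. The second gives $|\int dv\wedge d\alpha\wedge*\varphi_T|\lesssim\epsilon\|dv\|_{L^2}\|d\alpha\|_{L^2}$. Square \eqref{eq-gauge}, integrate, and use Proposition \ref{prop-G2}(3) again. The result is
\[3\|dv\|_{L^2}^2+\tfrac43\|d\alpha\|_{L^2}^2\lesssim\epsilon\big(\|dv\|_{L^2}^2+\|d\alpha\|_{L^2}^2\big).\]
For large $T$ this forces $dv=d\alpha=0$.
\end{proof}

The tangent cone $\varphi_0+\gamma_p$ varies with $p$. The next lemma removes this variation by a change of coordinates.

\begin{lemma}
For large $T$, $\varphi$ has nodal singularities along $\Sigma$ with rate $\mu$.
\end{lemma}

\begin{proof}
Fix a circle and write $w(\theta)=(b(\theta),A(\theta))$. Put $s(\theta)=\int_0^\theta e^{b}$ and $\ell=s(2\pi)$. With the notation \eqref{eq-mollify}, define
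\[\Phi:\Sp^1\times C\to(\R/\ell\Z)\times C,\qquad\Phi(\theta,z)=\big(\tilde s(\theta,r),\ e^{\tilde A(\theta,r)}z\big),\quad r=r(z).\]
Fix $\theta_0$ and $R>0$, and work on the universal cover in the region $|\theta-\theta_0|<R$, $R/2<r<2R$. Compare $\Phi$ with the affine map
\[\Phi^0(\theta,z)=\big(s(\theta_0)+e^{b(\theta_0)}(\theta-\theta_0),\ e^{A(\theta_0)}z\big).\]
Put $\epsilon_R=e^{-\delta T}\min(1,R^\mu)$. For $|\theta-\theta_0|<3R$ we have $|A(\theta)-A(\theta_0)|\lesssim\epsilon_R$, and $s$ differs from its affine approximation by $O(\epsilon_RR)$. The operation \eqref{eq-mollify} fixes affine functions, because $\varpi$ is even. It follows that, after rescaling the source and the target by $R^{-1}$, the difference $\Phi-\Phi^0$ is $O(\epsilon_R)$ in every $C^j$.

In particular, for large $T$ the map $\Phi$ is a local diffeomorphism on the smooth part. It is proper there, since $r\circ\Phi$ is comparable to $r$. So it is a covering map. It induces an isomorphism of fundamental groups, so it is a diffeomorphism between the smooth parts. On the singular circle it is the homeomorphism $s$. Thus $\Phi$ is a proper continuous bijection, and hence a homeomorphism.

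If $\theta(p)=\theta_0$, then $(\Phi^0)^*\varphi_0=\varphi_0+\gamma_p$. So at points with $\theta=\theta_0$ we have
\[|\nabla^j(\Phi^*\varphi_0-\varphi_0-\gamma_p)|=O(r^{\mu-j}).\]
Together with \eqref{eq-higher} and Definition \ref{def-block}(2), this gives $|\nabla^j(\varphi-\Phi^*\varphi_0)|=O(r^{\mu-j})$, uniformly in $\theta_0$. The map $\Psi=\Phi^{-1}$ has bounded rescaled derivatives of all orders, so it satisfies Definition \ref{def-nodal}.
\end{proof}

Finally, suppose that both $V_\pm^{\reg}$ are simply connected. Then $\pi_1(\Sp^1\times V_\pm^{\reg})$ is generated by the circle with coordinate $\theta_\pm$. The gluing identifies this circle with the circle with coordinate $\vartheta_\mp$, which is contractible in $V_\mp^{\reg}$. By van Kampen's theorem $M_T^{\reg}$ is simply connected.

A parallel 1-form on $M_T^{\reg}$ is therefore $du$ for a harmonic function $u$ with $|du|$ constant. The diameter is finite, so $u$ is bounded. Integration by parts gives
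\[\int_{\{\rho>R\}}|du|^2=O(R^5)\qquad\text{as }R\to0.\]
Hence $du=0$. By Proposition \ref{prop-G2}(4) the holonomy group is G$_2$. This completes the proof of Theorem \ref{thm-gluing}, and with it the proof of Theorem \ref{thm-main}.

\end{document}
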